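\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{\mathbb Z_\ell}
\newcommand\Q{\mathbb Q}
\newcommand\mc{\mathcal}
\newcommand\mf{\mathfrak}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{The Integral Tate Conjecture for Elliptic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove the integral Tate conjecture for one-cycles, in its strong form over a finite field of characteristic at least $5$, for threefolds fibered in genus one curves with nonconstant $j$-invariant and finite Mordell--Weil group. The Tate conjecture for divisors is needed only on the threefold itself. As an unconditional consequence, the Brauer--Manin obstruction is the only obstruction to zero-cycles of degree one on K3 and Enriques surfaces with such a fibration over global function fields. The cycles come from Heegner points.
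\end{abstract}

\section{Introduction}

Counterexamples to the integral Hodge conjecture have two classical sources. The topological examples of Atiyah and Hirzebruch~\cite{AH} survive over finite fields. Antieau~\cite{Ant} and Tripathy~\cite{Tri} found examples of this kind in codimension two from groups of type A, for every prime $\ell$, and Scavia and Suzuki~\cite{SS24} have examples of dimension four. The degenerations of Koll\'ar~\cite{Kol} and of Benoist and Ottem~\cite{BO} reach dimension three, but they say nothing over a finite field. The remaining question is whether the cycle class map
\begin{equation}\label{cl}
CH^2(X)\otimes\Z\to H^4(X,\Z(2))
\end{equation}
is onto for a smooth projective threefold $X$ over a finite field. It is closely tied to Question 5.4 of Colliot-Th\'el\`ene and Kahn~\cite{CTK}, and by~\cite{Sai} and~\cite{CT} it controls the local-global principle for zero-cycles on surfaces over global function fields.

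Assuming the Tate conjecture for \emph{all} surfaces, Schoen~\cite{Sch} proved the analogue of this surjectivity over $\overline{\mathbb F}_p$. Under the same assumption, Scavia and Suzuki~\cite{SS26} proved it over the finite field for liftable $X$ and almost all $\ell$. Without that assumption, \eqref{cl} is known to be onto for conic bundles over surfaces satisfying the Tate conjecture~\cite{PS}, for separably rationally connected fibrations over curves~\cite{Tia,TX}, for certain products under Galois-theoretic conditions~\cite{CTS,Sca}, and for the cube of the Fermat cubic at most primes~\cite{SS26}. Over $\overline{\mathbb F}_p$ there are also results for abelian and ordinary Calabi--Yau threefolds~\cite{Tot,Bra}, whose complex counterparts satisfy the integral Hodge conjecture. We prove the following.

\begin{thm}\label{main}
Let $F$ be a finite field of characteristic $p\ge5$. Let $f:X\to B$ be a morphism from a smooth projective geometrically integral threefold to a smooth projective surface, whose generic fiber is a smooth curve of genus one with Jacobian $E$. Suppose that $j(E)\notin F$ and that $E(F(B))$ is finite. If $X$ satisfies the Tate conjecture for divisors, then \eqref{cl} is onto for every prime $\ell\ne p$.
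\end{thm}

There is no condition on the singular fibers, and $f$ need not have a section. The Tate conjecture for $X$ is often automatic. For example, the Lefschetz theorem shows that Theorem~\ref{main} applies to every smooth hypersurface of bidegree $(d,3)$ in $\mathbb P^2\times\mathbb P^2$ with nonconstant $j$-invariant. By Th\'eor\`eme 2.2 of~\cite{CTK}, the theorem implies that $H^3_{nr}(X,\Q_\ell/\Z(2))$ is divisible. It also gives two unconditional statements about surfaces. The first is a case of Colliot-Th\'el\`ene's Conjecture 2.2 in~\cite{CT}.

\begin{thm}\label{k3}
Let $Y$ be a K3 or Enriques surface over a global field $K$ of characteristic $p\ge5$. Suppose $Y$ has a genus one fibration over $K$ whose generic fiber has Picard number one and $j$-invariant transcendental over $\mathbb F_p$. Let $\ell\ne p$, and let $z_v\in CH_0(Y_{K_v})$ be a family orthogonal to $\Br(Y)\{\ell\}$. Then for each $n$ there is a zero-cycle on $Y$ with the same class as $z_v$ in $H^4(Y_{K_v},\mu_{\ell^n}^{\otimes2})$ for all $v$. Moreover, the Brauer--Manin obstruction is the only obstruction to a zero-cycle of degree one on $Y$.
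\end{thm}

\begin{thm}\label{enr}
Let $p\ge5$, let $S$ be an Enriques surface over $\overline{\mathbb F}_p$ having an elliptic fibration with nonconstant $j$-invariant, and let $C$ be any smooth projective curve. Then $H^4(C\times S,\Z(2))$ is generated by cycle classes for all $\ell\ne p$.
\end{thm}

Over $\mathbb C$, the products $C\times S$ with $C$ very general of positive genus are the counterexamples of~\cite{BO}.

The strategy of forcing a Tate class onto a surface in $X$ by monodromy and Chebotarev's theorem is Schoen's. We arrange for the surface to be elliptic of analytic rank one, where Heegner points make the class algebraic. This recalls the search for fibers of Selmer rank one in~\cite{CTSS}, where finiteness of Tate--Shafarevich groups is assumed. The work lies in controlling the monodromy integrally at every prime, for arbitrary singular fibers. Our transitivity argument is modeled on Janssen's vanishing lattices~\cite{Jan}. The hypothesis on $E(F(B))$ is used only to keep the analytic rank at one, and we do not know how to remove it.

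\section{Background and Notation}

A bar denotes base change to $\overline F$, and a subscript $\Q$ denotes $\otimes\,\Q_\ell$. We write $H_2(W)$ for the $\ell$-adic Borel--Moore homology group over $F$ in which curves on $W$ have their classes. For smooth projective $W$, the Tate conjecture for divisors says that $H^2(W,\Z(1))=\Pic(W)\otimes\Z$, or equivalently that $T_\ell\Br(W)=0$. It descends along dominant rational maps, and it implies that divisors span the generalized $1$-eigenspace of Frobenius on $H^2(\overline W,\Q_\ell(1))$~\cite{Tat}.

Our source of cycles is the theorem of Qiu~\cite{Qiu}, announced for $p>3$ by Ulmer~\cite{Ulm}: \emph{an elliptic curve over a global function field whose $L$-function has a simple zero at $s=1$ satisfies the Birch and Swinnerton-Dyer conjecture.} It follows that $T_\ell\Br=0$ for a regular proper model of any torsor under such a curve~\cite[\S4]{Gro}.

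We begin by changing the model. Choose a dense affine open $U\subset B$ over which $f$ is smooth. After blowing up $B$ outside $U$, we may assume that $D=B\setminus U$ has simple normal crossings and that the strict transform of $X$ is flat over $B$~\cite{RG}. From now on $X$ is the normalization of this strict transform, and $X_0$ is the original threefold. Thus $X$ may be singular, but every fiber of $f$ is a curve. Since $U$ is affine, $D$ is geometrically connected. The fundamental class of $X$ gives a map $H^4(X,\Z(2))\to H_2(X)$ and a trace
$$\tr:\mc K:=Rf_*\Z(2)\to\Z(1)[-2].$$

Call $\alpha\in H^4(X,\Z(2))$ \emph{algebraic} if its image in $H_2(X)$ is a $\Z$-combination of curves, and \emph{rational} if it has rational degree on every surface in $X$. The intersection map from $H^4(X_0,\Z(2))$ to $\Hom(NS(X_0),\Z)$ has open image, so the classes that pull back to rational classes are dense. It is therefore enough to show that every rational $\alpha$ is algebraic. In doing so we may multiply $\alpha$ by an integer prime to $\ell$, and add an algebraic class.

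Let $\mc F=R^1f_*\Z(1)$ on $U$ be the Tate module of $E$. It has weight $-1$, and it is tamely ramified along every divisor because $p\ge5$. Its geometric monodromy is open in $SL_2(\Z)$, because $j$ is nonconstant~\cite{Igu}. The finiteness of $E(F(B))$ enters through the following fact:
\begin{equation}\label{fixed}
\text{Frobenius has no eigenvalue $1$ on }H^3_c(\overline U,\mc F(1))_\Q.
\end{equation}
Indeed, the dual space $H^1(\overline U,\mc F)_\Q$ is the middle graded piece of the Leray filtration on $H^2(\overline X_U,\Q_\ell(1))$. By weights, the generalized $1$-eigenspace of the latter group comes from $\overline X_0$, so it is spanned by $\Pic(X_U)$. This Picard group is rationally generated by an ample class and $\Pic(U)$, and so it contributes nothing to the middle piece.

\section{The Boundary}

We now construct a family of curves in $B$ that carries $\alpha$ near $D$. Let $X_1,\dots,X_r$ be the components of the reduced preimage $X_D$ of $D$, and let $e_i$ be the multiplicity of $X_i$ in $f^*D$. Choose dense opens $X_i^\circ\subset X_i$ so small that:
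\begin{itemize}
\item $X$ and $X_D$ are smooth along $X_i^\circ$, and $D$ is smooth along its image;
\item there are equations $y$ for $D$ and $w$ for $X_i$ with $y=uw^{e_i}$, where $u$ is a unit;
\item $X_i^\circ\to D$ is a smooth map followed by a purely inseparable map of curves, of degree $d_i$.
\end{itemize}

The complement of the $X_i^\circ$ in $X_D$ has cohomological dimension at most $3$. Hence $\bigoplus H^4_c(X_i^\circ,\Z(2))$ surjects onto $H^4(X_D,\Z(2))$. By duality, the $i$th summand is the maximal abelian pro-$\ell$ quotient of $\pi_1(X_i^\circ)$, and a closed point corresponds to its Frobenius. The closed points $z$ with $F(z)=F(f(z))$ have density one. So we may choose a finite set $\mc Z$ of such points, with distinct images in $D$, whose classes generate $H^4(X_D,\Z(2))$. By weights, the degree map $H^4(X_D,\Z(2))\to\Z^r$ has finite kernel.

We add two more such points $z_1,z_2$ to $\mc Z$, which will control a root number. Take a component $X_i$ lying over a pole of $j$, and write the invariant $-c_4/c_6$ of a Weierstrass equation for $E$ as $y^k\gamma$. Shrink $X_i^\circ$ so that $\gamma$ is a unit and $1/j$ is regular along it. By Chebotarev's theorem, we may choose $z_1,z_2\in X_i^\circ$ of equal degree at which $u^k\gamma$ is a square.

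For an integral cycle $\zeta=\sum_{\mc Z}n_zz$, put $\dv\zeta=\sum n_ze_zf(z)$, where $e_z=e_i$ for $z\in X_i$. The trace sends $[\zeta]$ to $c_1(\dv\zeta)\in H^2(D,\Z(1))$, as one sees on a germ of curve transverse to $X_D$ at $z$. Call $(\alpha,\zeta,L)$, with $L\in\Pic(B)$, a \emph{datum} if
$$\alpha|_{X_D}=[\zeta],\qquad \tr\alpha=c_1(L),\qquad L|_D\simeq\mc O(\dv\zeta).$$

Every rational $\alpha$ has a multiple, prime to $\ell$, that belongs to a datum with $n_{z_1}=n_{z_2}=0$. Indeed, $\alpha$ has rational degrees on the $X_i$, so $\alpha|_{X_D}=[\zeta]$ for some $\zeta$ with coefficients in $\mathbb Z_{(\ell)}$. The Tate conjecture holds for $B$, and $\tr\alpha$ has rational intersection numbers, so $\tr\alpha\in\Pic(B)\otimes\mathbb Z_{(\ell)}$. After clearing denominators, $L|_D$ and $\dv\zeta$ have the same $\ell$-adic class. They then differ by prime-to-$\ell$ torsion in the finitely generated group $\Pic(D)$.

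The product of an ample class on $X$ with the pullback of an ample class on $B$ is algebraic, and has positive degree on each $X_i$. The degree zero parts of $H^4(X_D,\Z(2))$ and $\Pic(D)$ are finite. So a multiple of this product belongs to a datum in which $L$ is ample, all the $n_z$ are positive and even, and $n_{z_2}(z_1-z_2)$ is trivial in both groups. We add a large multiple of this datum to that of $\alpha$. Then all $n_z\ge2$, both $n_{z_1}$ and $n_{z_2}$ are even, and $L$ is as positive as we please. We obtain a second datum, with the same $\alpha$ and $L$, by dropping $z_2$ and adding its coefficient to that of $z_1$. \emph{Until Section~\ref{rank} we work with either one of these two data.}

Let $\Sigma$ be the support of $\dv\zeta$. Fix a closed point $b\in U$, and put $I=I_DI_\Sigma I_b^2$. At each point $f(z)$, fix a function $x$ completing $y$ to a system of parameters. Since $H^1(B,L\otimes I)=0$, there is a section $s$ of $L$ that cuts out $\dv\zeta$ on $D$, vanishes doubly at $b$, and defines at each $f(z)\in\Sigma$ a smooth branch
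\begin{equation}\label{branch}
y=u(z)\,x^{n_ze_z}+\cdots.
\end{equation}
Let $T=s+H^0(B,L\otimes I)$, an affine space of dimension $m$. All of its members have these properties. We take $L$ so positive that $L\otimes I$ is globally generated and separates jets of order $14$ at $b$ and any two further points of $U$.

Blow up $b$, with exceptional divisor $\mc E$, and put $C_t=\dv(t)-2\mc E$ for $t\in T$. The double point at $b$ is needed only in the Appendix, for $\ell=2$. Let $\nu:\mc C\to B\times T$ be the total family. The part $\mc C^\circ$ over $U$ is an affine bundle over the blowup of $U$, and $\mc C$ is smooth over $T$ along $\Sigma\times T$. The singular members form an irreducible hypersurface $\Delta\subset T$. Its general member has one ordinary node, whose position makes $\Delta$ birational to an affine bundle over $U$. Put $T^\circ=T\setminus\Delta$.

For a complex $\mc G$ on $B$, pulled back to $B\times T$, put $\mc G_{\mc C}=R\nu_*\nu^!\mc G$. Let $Q(\mc G)$ be the direct image with proper supports, along $U\times T\to T$, of the cone of $\mc G_{\mc C}\to\mc G$. If $\mc G$ is lisse on $U$, purity and base change give a triangle
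\begin{equation}\label{gysin}
R\Gamma_c(\overline C{}_t^\circ,\mc G(-1))[-2]\to R\Gamma_c(\overline U,\mc G)\to Q(\mc G)_{\bar t}.
\end{equation}
We use this for $\mc G=\mc F(1)$ and $\mc G=\Z(2)$. By tameness along $\Sigma\times T$, these complexes are lisse on $T^\circ$.

Take a connected Galois cover of $\overline U$ that trivializes $\mc F/\ell$ and every class in $H^1(\overline U,\mc F/\ell)$ and $H^1(\overline U,\mathbb Z/\ell)$. Suppose that a smooth affine curve mapping to $\overline U$ has connected preimage in this cover. Then the cohomology of $\overline U$ relative to the curve, with coefficients in $\mc G^\vee/\ell$, is concentrated in degree $2$. By duality, the cone of its Gysin map is a free $\Z$-module in degree $2$. By Bertini's theorem~\cite[6.3]{Jou}, this applies to a general $C_t^\circ$. It also applies, after removing the singular point, to a general member with a prescribed jet at one point. Writing $Q=Q(\mc F(1))$, with cohomology sheaves $Q^i$, we conclude:
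\begin{equation}\label{conc}
\begin{gathered}
Q(\mc G)|_{T^\circ}\text{ is a free lisse sheaf placed in degree }2,\\
Q^3\text{ and }Q^4\text{ vanish at the generic point of }\Delta.
\end{gathered}
\end{equation}

\begin{lem}\label{xi}
There is a class $\xi\in H^3(T,Q)$ with the following property. Suppose $t\in T^\circ$ is a closed point of degree prime to $\ell$ such that $\xi_t=0$ and the $L$-function of $E$ over $F(C_t)$ has a simple zero at $1$. Then $\alpha$ is algebraic.
\end{lem}

\begin{proof}
We first lift the branches~\eqref{branch} to $X$. Let $z\in X_i$ occur in $\zeta$. Choose a smooth surface germ $\Theta\subset X$ through $z$, transverse to $X_i$, such that $x$ vanishes to order $d_i$ on $\Theta\cap X_i$. On the henselization of $\Theta\times T$ along $z\times T$, the preimage of $\mc C$ has equation $w^{e_i}=vx^{n_ze_i}$, where $v=1$ on $z\times T$. Write $e_i=e'e''$, with $e''$ the $\ell$-part. By Hensel's lemma $v=\rho^{e''}$ for some $\rho$. The cycle $\{w^{e'}=\rho x^{n_ze'}\}$ has degree $d_ie'$ over $\mc C$, and it meets $X_D\times T$ in $n_zd_ie'(z\times T)$. Divide it by the $\ell$-adic unit $d_ie'$ and sum over $z$. We obtain a class $\lambda\in H^4(D\times T,\mc K_{\mc C})$ of degree one on each branch, whose image in $H^4(D\times T,\mc K)$ is $[\zeta]=\alpha|_{X_D}$.

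Let $P(\mc G)$ be the homotopy fiber product of $\mc G$ and $\mc G_{\mc C}|_{D\times T}$ over $\mc G|_{D\times T}$. The pair $(\alpha,\lambda)$ lifts to a class $\tilde\alpha$ in the middle term of the exact sequence
$$H^4(B\times T,\mc K_{\mc C})\to H^4(B\times T,P(\mc K))\to H^4(T,Q(\mc K)).$$
Let $\alpha'$ be its image on the right.

The group $H^1(D\times T,\Z(1))=F^*\otimes\Z$ comes from $B\times T$. So by Mayer--Vietoris, a class in $H^2(B\times T,P(\Z(1)))$ is determined by its image in $H^2(B\times T,\Z(1))$ and its degrees on the branches. For $\tr\tilde\alpha$ these are $c_1(L)$ and $1$. Thus $\tr\tilde\alpha$ is the image of the fundamental class of $\mc C$, and $\tr\alpha'=0$. Over $U$, the cohomology sheaves of $\mc K$ are $\Z(2)$, $\mc F(1)$ and $\Z(1)$, and the trace is the projection to the last. Hence $\alpha'$ lifts to $H^4(T,Q(\tau_{\le1}\mc K))$. We let $\xi\in H^3(T,Q)$ be the image of such a lift.

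Now let $t$ be as in the statement. Since $\xi_t=0$, the class $\alpha'_t$ comes from $H^4(F(t),Q(\Z(2))_t)$, which vanishes by~\eqref{conc}. So $\tilde\alpha_t$ lifts to the restriction of $\mc K_{\mc C}$ to $B\times t$. Put $S=X\times_BC_t$. We obtain a class $\omega\in H_2(S)$ that pushes forward to $\alpha_{F(t)}$ and agrees with the cycle $\lambda_t$ over the henselization of $C_t$ at each point above $\Sigma$.

On the smooth surface $S^\circ$ above $C_t^\circ$, we have $\omega\in H^2(S^\circ,\Z(1))$. Its image in $T_\ell\Br(S^\circ)$ vanishes over these henselizations, so it is unramified on a regular proper model. By Qiu's theorem this image is zero. After subtracting a $\Z$-combination of curves, $\omega$ therefore comes from $H_2$ of the fibers above $\Sigma$. These fibers are curves, so that group is generated by their components. Hence $\alpha_{F(t)}$ is algebraic, and taking the norm shows that $\alpha$ is algebraic.
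\end{proof}

\section{Monodromy}

Let $M$ be a geometric stalk of $Q^2$ on $T^\circ$. The restriction $\xi\in H^1(T^\circ,M)$ is an affine space $A$ under $M$ with an action of $\pi_1(T^\circ)$. We have $\xi_t=0$ exactly when $\mathrm{Frob}_t$ has a fixed point on $A$. Let $\Gamma$ be the image of $\pi_1(\overline T{}^\circ)$ in the affine group of $A$.

Let $\mc H$ be the $H^1$ of $\overline C_t$ with coefficients in the middle extension of $\mc F_\Q$. It is an orthogonal local system, pure of weight zero. The multiplicity of the eigenvalue $1$ of $\mathrm{Frob}_t$ on $\mc H$ is the analytic rank of $E$ over $F(C_t)$. The triangle~\eqref{gysin} gives a map $M_\Q\to\mc H$, with image $V$ and kernel $R$. It shows that $R$ has negative weights and that $\mc H/V$ is a quotient of $H^3_c(\overline U,\mc F(1))_\Q$.

At the generic point of $\Delta$, the vanishing cycles $\Phi$ form a twist of the stalk of $\mc F$ at the node. By~\eqref{conc}, the canonical map $\delta^*:M\to\Phi$ is onto, and $\xi$ vanishes on the strict localization. So the inertia group fixes a point of $A$, and we use this point to extend $\delta^*$ to an affine map on $A$. By the Picard--Lefschetz formula, a generator of the image of inertia acts as
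$$\tau=1+N,\qquad N=\delta\delta^*,\qquad \delta:\Phi\to M,\qquad\delta^*\delta=0.$$
Here $\delta^*$ factors through $\mc H$, where $\delta$ is its adjoint. Thus $NR=0$, and $NM$ has rank two and injects into $V$. The letters $\tau$ and $N$ will range over all such elements. The groups they generate are conjugate under $\Gamma$.

\begin{lem}\label{gen}
The $\tau$ topologically generate $\Gamma$, and the modules $NM$ span $M$.
\end{lem}

\begin{proof}
The quotient of $\Gamma$ by the closed subgroup that the $\tau$ generate is a quotient of $\pi_1(\overline T)$, by purity. A general line surjects onto any given finite quotient of $\pi_1(\overline T)$, and $\mathbb A^1$ has no tame covers. So it suffices to show that $A$ is tame at infinity along a general line $t+c\sigma$.

The member at infinity is $\dv(\sigma)-2\mc E=D+G$, where $G$ is smooth, passes through $\Sigma$, and is transverse to $D$. The base points outside $\Sigma$ are simple. At a point of $\Sigma$, take $x$ to be an equation for $G$. Then $t/\sigma=(yv_1+x^nv_2)/(xy)$, with $v_1,v_2$ units. Each blowup $y\mapsto xy$ lowers $n$ by one and adds a reduced polar component, and after $n$ steps the base point is simple. So the resolved pencil has a reduced normal crossings fiber at infinity, and the horizontal boundary consists of sections.

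Since $\mc F$ is tame along this fiber and these sections, wild inertia acts trivially on $H^1_c(\overline C{}^\circ_t,\mc F)$~\cite{Nak}. It acts trivially on $H^2_c(\overline U,\mc F(1))$ as well. Being a pro-$p$ group, it then acts trivially on $M$ and on $A$.

For the second claim we must show that the coinvariants $M_\Gamma$ vanish. Up to a twist they equal $H_c^{2m+2}(\overline T{}^\circ,Q)$. Since $\mc C^\circ$ is an affine bundle over the blowup of $U$, the complex $R\Gamma_c(\overline T,Q)$ receives a contribution only from $\mc E$, in degree $2m+1$. Hence $H_c^{2m+2}(\overline T,Q)=0$. Also $H_c^{2m+1}(\overline\Delta,Q)=0$, by~\eqref{conc} and because $\dim\Delta=m-1$. The localization sequence finishes the proof.
\end{proof}

We need one explicit piece of monodromy, which is constructed in the Appendix.

\begin{lem}\label{block}
There are a unimodular symplectic $\Z$-module $H$ of rank $22$, a decomposition $M=W\oplus M'$ with $W=H\oplus H$, and a subgroup $Sp(H)\subset\Gamma$ that acts diagonally on $W$, acts trivially on $M'$, and fixes a point of $A$. For some $N$ we have $NM\subset W$.
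\end{lem}

\begin{lem}\label{lie}
The form on $V$ is nondegenerate. The group $\Gamma$ fixes a point $a_0\in A_\Q$ whose image in $A_\Q/R$ is fixed by $\pi_1(T^\circ)$. With $a_0$ as origin, the Lie algebra $\mf g$ generated by the $N$ is $\mf{so}(V)\ltimes\Hom(V,R)$.
\end{lem}

\begin{proof}
By Lemma~\ref{gen}, the orthogonal complement of $V$ is $\mc H^\Gamma$. Geometric monodromy on $\mc H$ is semisimple~\cite{Del} and $V_\Gamma=0$, so $V\cap\mc H^\Gamma=0$.

The group $H^1(\overline T{}^\circ,V)$ has positive weights~\cite{Del}. Hence $H^1(T^\circ,V)=0$, and $\pi_1(T^\circ)$ fixes a point of $A_\Q/R$. Any lift $a_0$ of this point satisfies $\tau a_0-a_0\in NM_\Q\cap R=0$.

A nonzero subrepresentation of $V\otimes\overline\Q_\ell$ is not killed by every $N$, so it meets some $NV\otimes\overline\Q_\ell$. The decomposition group of $\Delta$ acts on that plane through the monodromy of $\mc F$, up to a character, and hence irreducibly. So the subrepresentation contains the plane and all its conjugates. Thus $V$ is absolutely irreducible, and the image of $\mf g$ in $\mf{so}(V)$ is semisimple.

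Extend scalars to $\overline\Q_\ell$. Then $V$ is a tensor product over the simple factors. A nilpotent element with nonzero components in two factors has nonzero square, so each $N$ lies in a single factor. As the $N$ are conjugate, there is only one factor.

An $\mf{sl}_2$-triple through $N$ acts on $V$ by two copies of the standard representation and a trivial one. So $V$ has Dynkin index at most $2$. By Dynkin's tables~\cite{Dyn}, an irreducible orthogonal representation of a simple Lie algebra with index at most $2$ and dimension greater than $8$ is the standard representation of $\mf{so}(V)$. This applies because $W$ injects into $V$.

Finally, the kernel of $\mf g\to\mf{so}(V)$ is $\Hom(V,R')$ for some subspace $R'\subset R$. By complete reducibility $M_\Q/R'\simeq V\oplus R/R'$, and so $M_\Gamma=0$ forces $R'=R$.
\end{proof}

For $a\in A$, let $\mf q(a)$ be the square of the image of $a-a_0$ in $V$. This function is invariant under $\pi_1(T^\circ)$. Using the fixed point of Lemma~\ref{block}, write $a=(h_1,h_2;a')$ with $h_i\in H$ and $a'\in M'$. The space $W_\Q$ is an isotypic component of $V$ under $Sp(H)$. Therefore
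\begin{equation}\label{norm}
\mf q(a)=\kappa\,\langle h_1,h_2\rangle+\mf q(0,0;a')
\end{equation}
for a constant $\kappa\ne0$. Call $a$ \emph{good} if $h_1$ and $h_2$ are independent modulo $\ell$. By Witt's theorem, $Sp(H)$ is transitive on such pairs with a given value of $\langle h_1,h_2\rangle$.

\begin{lem}\label{trans}
Two good points with the same value of $\mf q$ are conjugate under $\Gamma$.
\end{lem}

\begin{proof}
Let $\mf n\subset\mathrm{End}(M)$ be the $\Z$-span of the $N$. We first claim that $M_1=W+\mf nW$ is all of $M$.

Each $N'$ has the form $v\mapsto\langle v,e\rangle e'-\langle v,e'\rangle e$ on $M_\Q$. Since $N$ is skew, $N'N$ acts on the lattice $N'M$ by a scalar, and so $N'NN'\in\Z N'$. The identity
$$\tau'N\tau'^{-1}=N+[N',N]-N'NN'$$
then shows that $\mf n$ is a Lie algebra.

Choose $\epsilon\in Sp(H)$ with no nonzero fixed vector, of order $2$ if $\ell$ is odd and of order $3$ if $\ell=2$. Write $Y\in\mf n$ as $Y_++Y_-$, where $Y_+\in\mf n$ is its average under conjugation by $\epsilon$. Then $Y_-M'\subset W$, so $Y_-M\subset M_1$. Also $Y_+$ preserves $W$, so for $v\in W$ we have
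$$Y_+Nv=[Y_+,N]v+NY_+v\in M_1.$$
Thus $M_1$ is stable under $\mf n$, and hence under $\Gamma$. It contains one of the modules $NM$, so it contains all of them. The claim follows from Lemma~\ref{gen}.

Next, fix $N=\delta\delta^*$ and $v\in W$. We show that a good point $a$ is conjugate to a good point congruent to $a+Nv$ modulo $W$. The restriction $\delta^*|_W$ and the $W$-component of $\delta$ each involve four vectors of $H$. These eight vectors lie in a unimodular summand $H_1$ of rank $16$.

By Witt's theorem, an element of $Sp(H)$ can give $h_1,h_2$ any prescribed components in $H_1$, while making their components in $H_1^\perp$ independent modulo $\ell$. In this way we can give $\delta^*a$ any value in its coset modulo $\delta^*W$. Applying $\tau^{\pm1}$ afterwards changes neither this coset nor the components in $H_1^\perp$. Let $\phi$ be the initial value of $\delta^*a$. Arrange the value $\phi+\delta^*v$ and apply $\tau$. Then arrange the value $\phi$ and apply $\tau^{-1}$. The result is good, and the net change modulo $W$ is $\delta\delta^*v=Nv$.

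By the claim, we can now move the first of our two points until it has the same component $a'$ as the second. Then~\eqref{norm} and Witt's theorem give an element of $Sp(H)$ carrying one to the other.
\end{proof}

\section{Analytic Rank One}\label{rank}

We now choose between the two data. For $t\in T^\circ$, the root number of $E$ over $F(C_t)$ is $\det(-\mathrm{Frob}_t\,|\,\mc H)$. The determinant of $\mc H$ has order at most two and is trivial on the geometric monodromy. So this sign has the same value $\det(-g\,|\,\mc H)$ for all $g\in\pi_1(T^\circ)$ of odd degree.

Compare the two families at points over a common extension of $F$ of odd degree $k$. The root number is a product of local factors, and these equal $1$ above $U$. Above $f(z)$ the Galois representation is tame, so it depends only on the exponent and leading coefficient in~\eqref{branch}. For $z\ne z_1,z_2$, the local factors are therefore the same in both families.

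Above $f(z_1)$ and $f(z_2)$, the exponent in~\eqref{branch} is even. By our choice of these points, $j$ has a pole and $-c_4/c_6$ is a square there. So $E$ has split multiplicative reduction, and each local factor is $-1$. The places above $f(z_1)$ occur in both families. Those above $f(z_2)$ occur only in the first, and their number $\gcd(k,\deg z_2)$ is odd. Hence the two families have opposite signs, and \emph{we choose the one with sign $-1$}.

Let $g\in\pi_1(T^\circ)$ have degree one. It has no eigenvalue $1$ on $R$, by weights, and none on $\mc H/V$, by~\eqref{fixed}. The latter space is orthogonal, so $\det(-g\,|\,\mc H/V)=1$. Hence
\begin{equation}\label{sign}
\det(-g\,|\,V)=-1.
\end{equation}

The good points have more than half the Haar measure of $A$. So there is a point $a$ such that $a$ and $ga$ are both good and $\mf q(a)\ne0$. We have $\mf q(ga)=\mf q(a)$. By Lemma~\ref{trans}, after multiplying $g$ by an element of $\pi_1(\overline T{}^\circ)$, we may assume that $ga=a$.

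Let $v\in V$ be the image of $a-a_0$. By~\eqref{sign}, we have $\det(-g\,|\,v^\perp)=1$. A general element of this component of $O(v^\perp)$ has no eigenvalue $1$. By Lemma~\ref{lie}, the stabilizer of $a$ in $\Gamma$ has open image in $SO(v^\perp)$. Modifying $g$ once more, we may therefore assume that $ga=a$ and that $1$ is a simple eigenvalue of $g$ on $\mc H$.

The same properties persist near $g$. If $g'\in\pi_1(T^\circ)$ is close to $g$, then~\eqref{sign} holds for $g'$. This forces an eigenvalue $1$ on $V$, which is simple on $\mc H$ by continuity. Moreover $g'$ fixes $a_0$ modulo $R$, and $g'-1$ is invertible on $R$. So the fixed points of $g'$ in $A_\Q$ form a line that varies continuously with $g'$. For $g'$ close to $g$, this line meets the open set $A$.

By Chebotarev's theorem, there is a closed point $t\in T^\circ$ of degree $1$ modulo $\ell$ whose Frobenius is conjugate to such a $g'$. Then $\xi_t=0$, and $E$ has analytic rank one over $F(C_t)$. Lemma~\ref{xi} shows that $\alpha$ is algebraic, which proves Theorem~\ref{main}. \qed

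\section{K3 and Enriques Surfaces}

We turn to Theorem~\ref{k3}. Write $K=F(C_0)$ for a smooth projective curve $C_0$ with constant field $F$. By resolution for threefolds~\cite{CP}, the fibration on $Y$ extends to a morphism $X\to B$ of smooth projective models over $C_0$. Its Mordell--Weil group is finite, since the generic fiber has Picard number one.

The Tate conjecture for divisors holds for $Y$ over $K$. For K3 surfaces this is the theorem of Madapusi Pera~\cite{MP}, and for Enriques surfaces it holds because $b_2=\rho$. Since $b_1(Y)=0$, the Leray sequence shows that the kernel of $H^2(\overline X,\Q_\ell(1))\to H^2(Y_{\overline K},\Q_\ell(1))$ is spanned by components of fibers. So $X$ satisfies the Tate conjecture for divisors, and \eqref{cl} is onto.

By Proposition 3.2 of~\cite{CT}, surjectivity of \eqref{cl} for $X$ implies the approximation statement of the theorem for $Y$. If the $z_v$ have degree one and are orthogonal to $\Br(Y)$, we thus obtain a zero-cycle of degree prime to $\ell$ for each $\ell\ne p$. The cycle $c_2(Y)$ has degree $24$ or $12$, which is prime to $p$. A combination of these cycles has degree one. \qed

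\medskip
For Theorem~\ref{enr}, the given fibration will usually have positive Mordell--Weil rank, and we remove this by a twist. The K\"unneth summands $H^0(C)\otimes H^4(S)$ and $H^2(C)\otimes H^2(S)$ are algebraic. It remains to treat the finite group $H^1(C)\otimes H^3(S)$.

The generic fiber of $S\to\mathbb P^1$ has a divisor of degree two. This defines an involution $\iota$ of $S$ that acts by $-1$ on the Jacobian $J$. Choose a smooth ample curve $C'\subset C\times C$ on which the swap acts as a nontrivial involution $\sigma$. Blow up the fixed locus of $\sigma\times\iota$ on $C'\times S$, and let $X$ be the quotient. It is smooth, and it is fibered in genus one curves over $(C'/\sigma)\times\mathbb P^1$.

The Mordell--Weil group of this fibration consists of the points of $J$ over $\overline{\mathbb F}_p(C'\times\mathbb P^1)$ on which $\sigma$ acts by $-1$. As $J$ is not isotrivial, all points over this field are already defined over $\overline{\mathbb F}_p(\mathbb P^1)$. So the group is killed by $2$. Moreover $H^2(X,\Q_\ell(1))$ is spanned by divisors. Theorem~\ref{main} therefore applies over every finite field of definition, and all torsion classes in $H^4(X,\Z(2))$ are algebraic.

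Pushing forward to $X$ and pulling back, we find that $c\otimes\beta+\sigma c\otimes\iota\beta$ is algebraic on $C'\times S$ for all $c\in H^1(C')$ and $\beta\in H^3(S)$. By the Lefschetz theorem, the two projections give a surjection $H^1(C')\to H^1(C)\oplus H^1(C)$. Given $c_0\in H^1(C)$, choose $c$ mapping to $(c_0,0)$. The class above then pushes forward to $c_0\otimes\beta$ under the first projection. \qed

\section{Appendix: $y^3+x^{13}$}

We prove Lemma~\ref{block}. Let $\mathbb A$ be the affine space over $\overline F$ of polynomials
$$h=y^3+x^{13}+\sum a_{ij}x^iy^j,\qquad i+j\ge2,\quad 3i+13j<39.$$
Let $Y_h$ be the divisor $\dv(h)-2\mc E$ on the blowup of the plane at the origin, completed by its one smooth point at infinity. It has arithmetic genus $11$. Put $H=H^1(Y_h,\Z)$ for generic $h$. We first show that the monodromy of this family is $Sp(H)$.

No $Y_h$ is singular at a point $(0,y)$ with $y\ne0$, and singularities on $\mc E$ occur in codimension two. Where $x\ne0$, the polynomials $h$ have arbitrary $2$-jets at one point, and arbitrary $1$-jets at two points with different $x$. Also, a cubic in $y$ has at most one double root. So in codimension one the discriminant is irreducible, and its general member is irreducible with one node. The inertia groups are thus generated by conjugate transvections. They generate the whole monodromy group, because the quotient by them defines an \'etale cover of $\mathbb A$ that is equivariant for a contracting action of $\mathbb G_m$, and such a cover is trivial.

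An invariant class in $H/\ell$ gives a $\mathbb Z/\ell$-cover of the family of smooth members, trivial along the section at infinity. This section meets the irreducible divisor above the discriminant transversally. So the cover is unramified there, and extends to the whole total space by purity. The affine part of the total space is an affine bundle over the blown-up plane, and hence the class is zero. It follows that the vanishing cycles span $H/\ell$. Since they are conjugate, the monodromy modulo $\ell$ is irreducible.

By McLaughlin's theorems~\cite{McL}, a proper irreducible subgroup of $Sp_{22}(\mathbb F_\ell)$ generated by transvections exists only for $\ell=2$. It is then an orthogonal group, $S_{23}$, or $S_{24}$. In none of these groups do the centers of three commuting transvections sum to zero. But if $h$ is general with a triple point at the origin, then $Y_h$ is the union of $\mc E$ and an irreducible curve meeting it in three nodes. The quadratic terms of $h$ smooth these nodes independently. Their vanishing cycles are nonzero and pairwise orthogonal, and they sum to zero. So the monodromy surjects onto $Sp(H/\ell)$. By~\cite{LSTX}, a closed subgroup of $Sp(H)$ with this property is all of $Sp(H)$.

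We now insert this family into $T$. Choose local coordinates $x,y$ at a geometric point above $b$, which we also call $b$, with maximal ideal $\mf m$. Let $t_0\in T(\overline F)$ be general among the sections with equation $y^3+x^{13}$ modulo $\mf m^{14}$. Choose an affine linear map $\phi:\mathbb A\to\overline T$ with $\phi(0)=t_0$, such that $\phi(h)$ has equation $h$ modulo $\mf m^{14}$. Let $h$ be the generic polynomial, over $k=\overline F(\mathbb A)$, and consider the curve $C$ over $k((\varepsilon))$ corresponding to
$$\phi\bigl(\varepsilon^{39}h(x/\varepsilon^3,y/\varepsilon^{13})\bigr).$$

In the coordinates $x,y$, this curve reduces to $C_{t_0}=\mc E+C_0$, where $C_0$ is unibranch on $\mc E$ and smooth elsewhere. In the coordinates $x/\varepsilon^3,y/\varepsilon^{13}$, it reduces to $Y_h$. The singularity has $\delta$-invariant $12$, so the genera of $Y_h$ and of the normalization $\tilde C_0$ add up to the genus of $C$. Hence $C$ is smooth, and its stable reduction is of compact type, with components $\tilde C_0$ and $Y_h$. The map to $B$ contracts $Y_h$ to $b$.

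The dual of $M$ is, up to a twist, the relative cohomology group $H^2(\overline U,\overline C{}^\circ;\mc F)$. Specialization to a curve of compact type does not change $H^0$ or $H^1$. Since $Y_h$ is contracted, this group splits as
$$H^2(\overline U,\tilde C_0^\circ;\mc F)\ \oplus\ H^1(Y_h,\Z)\otimes\mc F_b.$$
The Galois group of $k((\varepsilon))$ acts trivially on the first summand, and through the monodromy $Sp(H)$ on the second. Dualizing gives $M=M'\oplus W$.

To find a fixed point on $A$, apply the Bertini argument preceding~\eqref{conc} to $C_0^\circ\setminus\mc E$. It gives $Q^3_{t_0}\simeq H^2(\mc E,\mc F)=\mc F_b(-1)$, which is torsion-free of weight one. The germ of $\xi$ at $t_0$ is fixed by a power of Frobenius, so it is zero. Our Galois group factors through the fundamental group of the part of the strict localization at $t_0$ lying over $T^\circ$. It therefore fixes a point of $A$.

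Finally, replace $k$ by the strict henselization of $\mathbb A$ at the generic point of its discriminant. Over the resulting two-dimensional base, and for $\varepsilon\ne0$, the curve $C$ is smooth except along a regular divisor transverse to $\varepsilon=0$. There it has the single node inherited from $Y_h$. The monodromy around $\varepsilon=0$ is trivial. So by Abhyankar's lemma, the inertia along this divisor acts as the inertia of the family $Y_h$ does, through transvections in $Sp(H)$. These are powers of some $\tau$. Since $M$ is torsion-free and $W$ is a direct summand, $NM\subset W$ for the corresponding $N$. \qed

\begin{thebibliography}{99}
\bibitem{Ant} B. Antieau, \emph{On the integral Tate conjecture for finite fields and representation theory}, arXiv:1504.04879.
\bibitem{AH} M. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology 1 (1962).
\bibitem{BO} O. Benoist and J. C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. 95 (2020).
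\bibitem{Bra} L. Brantner, \emph{The Tate conjecture for ordinary Calabi--Yau threefolds}, arXiv:2610.13939.
\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67 (1999).
\bibitem{CTK} J.-L. Colliot-Th\'el\`ene and B. Kahn, \emph{Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory 11 (2013).
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and F. Scavia, \emph{Sur la conjecture de Tate enti\`ere pour le produit d'une courbe et d'une surface $CH_0$-triviale sur un corps fini}, arXiv:2001.10515.
\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov and P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. 134 (1998).
\bibitem{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008), 321 (2009).
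\bibitem{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Dyn} E. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Amer. Math. Soc. Transl. (2) 6 (1957).
\bibitem{Gro} A. Grothendieck, \emph{Le groupe de Brauer III}, in Dix expos\'es sur la cohomologie des sch\'emas (1968).
\bibitem{Igu} J. Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. 81 (1959).
\bibitem{Jan} W. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983).
\bibitem{Jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser (1983).
\bibitem{Kol} J. Koll\'ar, \emph{Trento examples}, Lecture Notes in Math. 1515 (1992).
\bibitem{LSTX} A. Landesman, A. Swaminathan, J. Tao and Y. Xu, \emph{Lifting subgroups of symplectic groups over $\mathbb Z/\ell\mathbb Z$}, arXiv:1607.04698.
\bibitem{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
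\bibitem{McL} J. McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. 18 (1967); \emph{Some subgroups of $SL_n(\mathbb F_2)$}, Illinois J. Math. 13 (1969).
\bibitem{Nak} C. Nakayama, \emph{Nearby cycles for log smooth families}, Compositio Math. 112 (1998).
\bibitem{PS} R. Parimala and V. Suresh, \emph{Degree three cohomology of function fields of surfaces}, arXiv:1012.5367.
\bibitem{Qiu} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. 384 (2022).
\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
\bibitem{Sai} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989).
\bibitem{Sca} F. Scavia, \emph{Autour de la conjecture de Tate enti\`ere pour certains produits de dimension $3$ sur un corps fini}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).
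\bibitem{SS24} F. Scavia and F. Suzuki, \emph{Non-algebraic geometrically trivial cohomology classes over finite fields}, Adv. Math. (2024).
\bibitem{SS26} F. Scavia and F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem{Sch} C. Schoen, \emph{An integral analog of the Tate conjecture for one dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).
\bibitem{Tat} J. Tate, \emph{Conjectures on algebraic cycles in $\ell$-adic cohomology}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem{Tia} Z. Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, arXiv:2211.15915.
\bibitem{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\bibitem{Tot} B. Totaro, \emph{The integral Hodge conjecture for $3$-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu 20 (2021).
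\bibitem{Tri} A. Tripathy, \emph{Further counterexamples to the integral Hodge conjecture}, arXiv preprint (2016).
\bibitem{Ulm} D. Ulmer, \emph{Elliptic curves and analogies between number fields and function fields}, MSRI Publ. 49 (2004).
\end{thebibliography}
\end{document}
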